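\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\td}{\widetilde}
\newcommand{\cp}{c_{\rm p}}
\newcommand{\cs}{c_{\rm s}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{assumption}[proposition]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{The inverse problem for a self-gravitating solid-fluid planet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the elastic-gravitational equations of a rotating, self-gravitating planet made of finitely many isotropic solid and inviscid fluid layers of unknown shape. We prove that the Neumann to Dirichlet map on an arbitrarily small part of the surface, known for an arbitrarily short time, determines the density, the shear modulus and all interfaces. It also determines the bulk modulus, except possibly on open sets where an explicit vector field built from the density and the shear modulus is conformal Killing. An example shows that an exception is needed. No symmetry is assumed, and there is no condition on the rays or on the order of the wave speeds. The same conclusions follow from the gravitational response of the planet to masses moved outside it.
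\end{abstract}

\maketitle

\section{Introduction}

Most of what is known about the deep interior of the Earth comes from recordings of its motion at the surface. The equations used for this in global seismology describe a rotating body with solid and liquid parts, held together by its own gravity \cite{DT,dHHP}. They couple the displacement to the perturbation of the gravitational potential, which solves a Poisson equation in the whole space. The purpose of this work is to show that surface measurements determine the coefficients of this system, together with the number, shape and type of its layers.

The mathematical literature on this question mostly leaves gravity out. Eptaminitakis and Stefanov \cite{ES} study a solid enclosing a fluid. From the Neumann to Dirichlet map on the whole surface, over a long time, they recover the interface, the three wave speeds and, under a further condition, the density of the solid. They need strictly convex foliations for the three speeds and an inequality between two of them at the interface, and they do not separate the density of the fluid from its bulk modulus. Foliation conditions are also used for solid bodies, with or without interfaces, in \cite{SUV,CdHKU,BdHKU,Zhai}. For a single smooth solid with data on the whole boundary, uniqueness without such conditions was obtained recently, in \cite{OAI,DD} for the static problem and in \cite{DDDZ} for the dynamic one. With self-gravitation, Bhattacharyya, de Hoop and Katsnelson \cite{BdHK} treat an acoustic model by means of high frequency waves, again under geometric hypotheses. We know of no earlier uniqueness theorem for the three dimensional structure of a self-gravitating elastic body.

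Our main result is Theorem~\ref{thm:seismic}. We apply tractions on an arbitrarily small open part of the surface, and record the displacement there for an arbitrarily short time. These data determine the density $\rho$ and the shear modulus $\mu$ everywhere, and therefore all interfaces and all fluid regions. They determine the remaining Lam\'e parameter $\lambda$ on the support of a tensor $S$ which is computed from $\rho$ and $\mu$, see \eqref{eq:S}. This support is the whole planet, unless a certain vector field is conformal Killing on some open set. In Theorem~\ref{thm:tidal} we reach the same conclusions without touching the planet, by moving masses in a ball outside it and recording there the change in its gravitational field. By contrast, the static exterior field does not determine even a radial density.

Without gravity, finite speed of propagation rules out such a theorem, and our proof does not use rays. A traction moves mass near the surface. The resulting potential $h$ acts at once on the whole planet, whose deformation changes the gravitational field, and hence the motion, at the source. Elasto-gravitational signals that arrive before the seismic waves have been observed \cite{Vallee}, and they were used to determine a source in a known medium in \cite{BdHFV}. That nonlocality can help in an inverse problem is familiar from the fractional Calder\'on problem \cite{GSU}. Here, however, the forces that reach the interior are far from arbitrary: they are gradients of harmonic functions.

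We take the Laplace transform in time and expand in powers of $1/s$, where $s$ is the dual variable. The first step is to extract from the surface data the response of the planet to the forces $\n h$. Its terms of order $s^{-2}$ and $s^{-4}$ give $\int\rho\,\n h\cdot\n h'$ and $\int\mu\,\n^2h:\n^2h'$. For a spherical star, the first of these is a known sum rule \cite{Reis}. The two integrals determine $\rho$ and $\mu$ by Calder\'on's argument \cite{Cal}, which Ikehata \cite{Ike} applied to the linearized elastic problem. The parameter $\lambda$ is harder to see, since $\n h$ is divergence free. Its interior values first appear at order $s^{-8}$, after several terms produced by boundary layers at the interfaces. Once these are removed, we have to show that the products $(S:\n^2h)(S:\n^2h')$ are complete on $\{S\ne0\}$, for a variable tensor $S$. We prove this by an $L^2$ estimate in the spirit of Cordes \cite{Cordes}, which needs no regularity of $S$ and no information on its zeros.

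These are uniqueness theorems. They rest on a weak physical effect and on harmonic continuation, and we claim no stability. They do not cover the case of zero gravitational constant. We assume that the surface is solid and that $\mu$ jumps across each interface, and we neglect deviatoric prestress.

The model is described in Section~\ref{sec:setup}, and its weak formulation in Section~\ref{sec:wp}. In Section~\ref{sec:param} we construct and justify parametrices for large $s$. Section~\ref{sec:harm} contains the results on products of harmonic functions. The two theorems are stated and proved in Section~\ref{sec:ip}. A computation with spherical harmonics is left to Appendix~\ref{app}.

\section{The setup and main model}\label{sec:setup}

Let $M\subset\R^3$ be a bounded connected open set with smooth boundary, and let $\Gamma\subset M$ be a finite union of disjoint smooth closed surfaces. The components of $M\setminus\Gamma$ are the \emph{layers}. Set $\Sigma=\Gamma\cup\p M$, and let $\nu$ be a unit normal to $\Sigma$ which points outward on $\p M$. Near $\Sigma$ we write $x=y+x_3\nu(y)$ with $y\in\Sigma$. The limits of a function $w$ from $\pm x_3>0$ are $w^\pm$, and $[w]=w^+-w^-$. \emph{Piecewise smooth} means smooth up to the boundary in each component of $\R^3\setminus\Sigma$.

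The density $\rho$ and the Lam\'e parameters $\lambda,\mu$ are piecewise smooth and vanish outside $\overline M$. On the closure of each layer, $\rho>0$, $3\lambda+2\mu>0$, and either $\mu>0$ (a solid layer) or $\mu\equiv0$ (a fluid layer). We put
\[
\beta=\lambda+2\mu,\qquad \cp=\sqrt{\beta/\rho},\qquad \cs=\sqrt{\mu/\rho}.
\]

\begin{assumption}\label{as:jump}
We have $[\mu]\neq0$ at every point of $\Sigma$.
\end{assumption}

In particular the surface is solid, and each fluid layer borders only on solid ones. We call $(M,\Gamma,\rho,\lambda,\mu)$ a \emph{planet}. The gravitational constant $G>0$ and the angular velocity $\Omega\in\R^3$, which may be zero, are fixed. The geopotential $\Phi$ and the initial pressure $p\in H^1_0(M)$ are defined by
\begin{equation}\label{eq:Phi}
\Phi(x)=-G\int\frac{\rho(x')}{|x-x'|}\,dx'-\frac12|\Omega\times x|^2,\qquad \Delta p=-\dv(\rho\n\Phi)\ \text{ in }M.
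\end{equation}
Both depend only on $\rho$, and $\Delta\Phi=4\pi G\rho-2|\Omega|^2$. They are continuous and piecewise smooth, by regularity for transmission problems \cite[Ch.~4]{McLean}.

For a displacement $u=(u^1,u^2,u^3)$, let $\varepsilon(u)$ be its symmetrized gradient and let $\sigma(u)=\lambda(\dv u)I+2\mu\,\varepsilon(u)$. The perturbation $\phi_u$ of the potential is the solution of
\[
\Delta\phi_u=-4\pi G\dv(\rho u)\quad\text{in }\R^3
\]
which tends to zero at infinity. Set $Ju=2\Omega\times u$ and
\begin{align*}
Lu&=-\rho^{-1}\Big(\dv\sigma(u)+\sum_j(\p_jp)\n u^j-(\dv u)\n p\Big)+(\n^2\Phi)u&&\text{in each layer},\\
\mathcal Bu&=[\sigma(u)\nu]+\big([u]\cdot\n_\Sigma\, p\big)\nu&&\text{on }\Sigma,
\end{align*}
where $\n_\Sigma$ is the tangential gradient. On $\p M$ we have $\mathcal Bu=-\sigma(u)\nu$. Given a force $F$ per unit mass and a surface traction $f$, we study the system
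\begin{subequations}\label{eq:sys}
\begin{align}
\p_t^2u+J\p_tu+Lu+\n\phi_u&=F&&\text{in }M\setminus\Gamma,\\
[u]&=0&&\text{on solid-solid interfaces},\label{eq:kin1}\\
[u]\cdot\nu&=0&&\text{on solid-fluid interfaces},\label{eq:kin2}\\
\mathcal Bu&=0&&\text{on }\Gamma,\\
\sigma(u)\nu&=f&&\text{on }\p M,
\end{align}
\end{subequations}
with $u=0$ for $t\le0$.

\begin{remark}
If the planet is in hydrostatic equilibrium, then $\n p=-\rho\n\Phi$, so that
\begin{equation}\label{eq:hydro}
Lu=-\rho^{-1}\dv\sigma(u)+\n(u\cdot\n\Phi)-(\dv u)\n\Phi,
\end{equation}
and \eqref{eq:sys} is the standard elastic-gravitational system \cite[Ch.~3]{DT}. We do not require equilibrium, so $\rho$ is arbitrary. Part of the weight is then carried by a deviatoric prestress, which is neglected. The second equation in \eqref{eq:Phi} is one way to fix the remaining pressure. Our proofs work for any rule that assigns to $\rho$ a continuous piecewise smooth $p$ vanishing on $\p M$. For $G=0$ and $\Omega=0$, \eqref{eq:sys} reduces to the displacement formulation in \cite{ES}, with Euclidean background metric.
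\end{remark}

The recovery of $\lambda$ involves the following vector field and trace free symmetric tensor, defined in each layer:
\begin{equation}\label{eq:S}
X=\rho^{-1}\n(2\mu+p)-\n\Phi+4(\Omega\cdot x)\Omega,\qquad S=\varepsilon(X)-\tfrac13(\dv X)I .
\end{equation}

\section{Well posedness of the elastic-gravitational system}\label{sec:wp}

Let $M_{\rm f}$ be the union of the fluid layers and $M_{\rm s}=M\setminus\overline{M_{\rm f}}$. We write $(u,v)=\int_M\rho\,u\cdot v$, with norm $\|\cdot\|$. Estimates are made for real fields, and all forms are extended bilinearly to complex ones. As in \cite{ES}, the energy space is
\[
V=\{u\in L^2(M;\R^3):\ \dv u\in L^2(M),\ u|_{M_{\rm s}}\in H^1(M_{\rm s};\R^3)\}.
\]
A piecewise smooth field lies in $V$ exactly when it satisfies \eqref{eq:kin1} and \eqref{eq:kin2}. Traces of elements of $V$ on $\Sigma$ are taken from a solid side. For $u,v\in C^\infty(\overline M)$ set
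\begin{multline}\label{eq:a}
a(u,v)=\int_M\Big(\lambda\dv u\dv v+2\mu\,\varepsilon(u):\varepsilon(v)+p\Big(\sum_{i,j}\p_iu^j\p_jv^i-\dv u\dv v\Big)\Big)dx\\
+\big((\n^2\Phi)u,v\big)+(\n\phi_u,v).
\end{multline}
The last term equals $-4\pi G\int\Pi(\rho u)\cdot\rho v$, where $\Pi$ is the orthogonal projection of $L^2(\R^3;\R^3)$ onto gradients. Thus $a$ is symmetric.

\begin{lemma}\label{lm:form}
The space $C^\infty(\overline M)$ is dense in $V$, the form $a$ extends continuously to $V$, and $a(u,u)\geq c\|u\|_V^2-C\|u\|^2$ with $c>0$. If $u,v\in V$ and $u$ is piecewise smooth, then
\begin{equation}\label{eq:green}
a(u,v)=(Lu+\n\phi_u,v)-\int_\Sigma\mathcal Bu\cdot v .
\end{equation}
\end{lemma}

\begin{proof}
Subtract from $u\in V$ an $H^1(M)$ extension of $u|_{M_{\rm s}}$. The difference vanishes in $M_{\rm s}$ and has zero normal trace on $\p M_{\rm f}$, so it is a limit in $V$ of fields in $C_c^\infty(M_{\rm f})$. This proves density.

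Since $p$ is Lipschitz and vanishes on $\p M$, the term of \eqref{eq:a} containing $p$ equals
\[
\int_M\n p\cdot\big(v\dv u-(v\cdot\n)u\big).
\]
In the fluid we integrate by parts once more. With $n$ the outer normal of $M_{\rm f}$,
\begin{equation}\label{eq:ibp}
-\int_{M_{\rm f}}\n p\cdot(v\cdot\n)u=\int_{M_{\rm f}}\big((u\cdot\n p)\dv v+(\n^2p)u\cdot v\big)-\int_{\p M_{\rm f}}(u\cdot\n p)(v\cdot n).
\end{equation}
Read the traces of $u$ and $v$ from the solid side, and use $\|u\|^2_{L^2(\Sigma)}\le C\|u\|\|u\|_V$. It follows that the term containing $p$ is bounded by $C(\|u\|_V\|v\|+\|u\|\|v\|_V)$. Korn's inequality in $M_{\rm s}$ now gives the lower bound.

It suffices to prove \eqref{eq:green} for smooth $v$. Undoing the integration by parts \eqref{eq:ibp} produces the fluid trace of $u$, so a term $-\int_{\p M_{\rm f}}([u]\cdot\n_\Sigma p)(v\cdot\nu)$ remains. The usual Green formula for $\sigma$ gives the rest.
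\end{proof}

We identify $(F,f)$ with the functional $\ell(v)=\int_M\rho F\cdot v+\int_{\p M}f\cdot v$ on $V$. The weak form of \eqref{eq:sys} is $(\p_t^2u+J\p_tu,v)+a(u,v)=\ell(v)$ for all $v\in V$. The operator $J$ is bounded and skew. By Lemma~\ref{lm:form} and the energy method \cite[Ch.~3]{LM}, each $\ell\in C_c^\infty((0,\infty);V^*)$ gives a unique solution, and
\begin{equation}\label{eq:growth}
\|u(t)\|_V\le Ce^{Ct}\sup_{t'}\big(\|\ell(t')\|_{V^*}+\|\p_t\ell(t')\|_{V^*}\big).
\end{equation}

From now on $s$ is a large real parameter. The form $Q_s(u,v)=s^2(u,v)+s(Ju,v)+a(u,v)$ satisfies
\begin{equation}\label{eq:coercive}
Q_s(u,u)\geq c\big(s^2\|u\|^2+\|u\|_V^2\big).
\end{equation}
Hence the equation $Q_s(R\ell,\cdot)=\ell$ defines an operator $R=R(s):V^*\to V$, bounded uniformly in $s$. It maps the Laplace transform of the source to that of the solution. Let $R'$ be the same operator with $-\Omega$ in place of $\Omega$. This change leaves $a$ and $S$ as they are and transposes $Q_s$, so
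\begin{equation}\label{eq:recip}
\ell'(R\ell)=\ell(R'\ell'),\qquad \ell,\ell'\in V^*.
\end{equation}
We write $RF$ or $Rf$ when only one of the two sources is present.

\begin{lemma}\label{lm:moments}
For $F,F'\in V$ we have, as $s\to\infty$,
\[
(RF,F')=s^{-2}(F,F')-s^{-3}(JF,F')+s^{-4}\big((J^2F,F')-a(F,F')\big)+o(s^{-4}).
\]
\end{lemma}

\begin{proof}
The field $w=s^2RF-F$ satisfies
\begin{equation}\label{eq:w}
Q_s(w,v)=-s(JF,v)-a(F,v),\qquad v\in V.
\end{equation}
Taking $v=w$ shows that $s\|w\|+\|w\|_V$ is bounded. So $w\to0$ weakly in $V$. Dividing \eqref{eq:w} by $s$, we see that $sw\to-JF$ weakly in $L^2$. Now take $v=F'$ in \eqref{eq:w}.
\end{proof}

\section{Boundary layer parametrices}\label{sec:param}

To expand further we need boundary layers at $\Sigma$, which we construct by the method of Vishik and Lyusternik \cite{VL}. A \emph{profile} is a function $U(y,\tau)$ on $\Sigma\times\R$ which is smooth for $\tau\ge0$ and for $\tau\le0$, and which decays exponentially in $|\tau|$ with all its derivatives. On $\p M$, profiles of displacements live on $\tau\le0$. We set
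\[
U^\sharp(x)=\chi(x_3)U(y,sx_3),
\]
where $\chi$ is a cutoff with small support, equal to $1$ near $0$. A differential operator with piecewise smooth coefficients turns $U^\sharp$ into an asymptotic series of such terms: one replaces $\p_{x_3}$ by $s\p_\tau$ and expands the coefficients in powers of $x_3=\tau/s$. We denote the normal and tangential parts of a vector profile by $U^\nu$ and $U^T$.

\subsection{Smooth sources}\label{ssec:smooth}

Let $F\in C^\infty(\overline M)$ and $f\in C^\infty(\p M)$ be independent of $s$. We look for $u=RF+Rf$ and its potential in the form
\begin{equation}\label{eq:exp}
u\sim\sum_{k\geq1}s^{-k}(u_k+U_k^\sharp),\qquad \phi_u\sim\sum_{k\ge1}s^{-k}(\phi_k+\Psi_k^\sharp),
\end{equation}
with $u_k,\phi_k$ piecewise smooth. Terms with $k\le0$ are zero, and $\Psi_1=0$. Equating powers of $s$ gives the following four steps for $k=1,2,\dots$.

\smallskip
(i) In each layer,
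\begin{equation}\label{eq:rec}
u_k=\delta_{k2}F-Ju_{k-1}-Lu_{k-2}-\n\phi_{k-2}.
\end{equation}

(ii) On each side of $\Sigma$, with coefficients evaluated at $x_3=\pm0$, the profiles
\[
(\rho-\beta\p_\tau^2)U_k^\nu\quad\text{and}\quad(\rho-\mu\p_\tau^2)U_k^T
\]
are given linear differential expressions in the $U_j,\Psi_j$ with $j<k$. At $\tau=0$, the sum $u_k+U_k$ must satisfy \eqref{eq:kin1} and \eqref{eq:kin2}, and
\begin{equation}\label{eq:trac}
[\beta\,\p_\tau U_k^\nu\,\nu+\mu\,\p_\tau U_k^T]=-\delta_{k1}f-\mathcal Bu_{k-1}-\mathcal B_0U_{k-1}.
\end{equation}
Here $f=0$ on $\Gamma$, and $\mathcal B_0$ is the part of $\mathcal B$ without normal derivatives. On a fluid side, $U_k^T$ is found algebraically and enters none of these conditions. The other equations have the decaying homogeneous solutions $e^{-|\tau|/\cp}$ and $e^{-|\tau|/\cs}$. The conditions at $\tau=0$ fix their coefficients uniquely, because
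\[
Z_{\rm p}=\rho^+\cp^++\rho^-\cp^-\quad\text{and}\quad Z_{\rm s}=\rho^+\cs^++\rho^-\cs^-
\]
are positive. On $\p M$ we omit all terms with superscript $+$, here and below.

(iii) Poisson's equation expresses $\p_\tau^2\Psi_{k+1}$ through the $U_j,\Psi_j$ with $j\le k$. We integrate twice from $\tau=\pm\infty$. On the outer side of $\p M$ this gives $\Psi_{k+1}=0$.

(iv) The function $\phi_k$ tends to zero at infinity, solves $\Delta\phi_k=-4\pi G\dv(\rho u_k)$ off $\Sigma$, and has the jumps
\begin{equation}\label{eq:phijump}
[\phi_k]=-[\Psi_k],\qquad[\p_\nu\phi_k]=-\big[\p_\tau\Psi_{k+1}+4\pi G\rho\,(u_k+U_k)\cdot\nu\big].
\end{equation}
It is the sum of a volume potential and two layer potentials, and it is piecewise smooth.

\smallskip
Steps (ii) and (iii) are local in $y$. They involve only the Taylor series at $\Sigma$ of $\rho,\lambda,\mu,p$ and $\n^2\Phi$.

\subsection{Oscillating tractions}\label{ssec:osc}

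Next let $F=0$ and $f=e^{is\varphi}f_0$, where $f_0,\varphi$ are smooth on $\p M$, $\varphi$ is real, and $\eta=\n_\Sigma\varphi\neq0$ on $\supp f_0$. In this case no interior terms are needed:
\begin{equation}\label{eq:exposc}
u\sim e^{is\varphi(y)}\sum_{k\ge1}s^{-k}U_k^\sharp,\qquad\phi_u\sim e^{is\varphi(y)}\sum_{k\geq2}s^{-k}\Psi_k^\sharp .
\end{equation}
Indeed, freeze the coefficients at $y$. The equations for $U_1$ say that $w(x)=e^{i\eta\cdot x}U_1(y,x\cdot\nu)$ solves
\begin{equation}\label{eq:half}
\rho w=\dv\sigma(w)\ \text{ for }x\cdot\nu<0,\qquad\sigma(w)\nu=e^{i\eta\cdot x}f_0(y)\ \text{ for }x\cdot\nu=0.
\end{equation}
This is a constant coefficient problem on a half line, and it is coercive by Korn's inequality. So it has a unique decaying solution, which depends smoothly on $y$ and $\eta$, also near $\eta=0$. Each later $U_k$ solves the same problem, with right hand sides given by earlier terms. For the potential, $(\p_\tau^2-|\eta|^2)\Psi_{k+1}$ is given on both half lines, and we require
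\[
[\Psi_{k+1}]=0,\qquad[\p_\tau\Psi_{k+1}+4\pi G\rho U_k^\nu]=0 .
\]
This has a unique decaying solution since $\eta\ne0$. All the profiles are supported over $\supp f_0$.

\subsection{Justification of the parametrices}

\begin{proposition}\label{prop:just}
Let $u^{(N)},\phi^{(N)}$ be the sums over $k\le N$ in \eqref{eq:exp} or in \eqref{eq:exposc}. Then
\[
\|u-u^{(N)}\|_V+\|\n(\phi_u-\phi^{(N)})\|_{L^2(\R^3)}=O(s^{1-N}).
\]
\end{proposition}

\begin{proof}
By construction $u^{(N)}\in V$ and $\phi^{(N)}$ is continuous. The remaining equations and jump conditions hold with errors that are uniformly $O(s^{1-N})$ and supported in a fixed compact set. Thus the Laplacian of $\phi^{(N)}-\phi_{u^{(N)}}$ is the sum of a function and a density on $\Sigma$ of that size, and its gradient is $O(s^{1-N})$ in $L^2$. By \eqref{eq:green}, $|Q_s(u-u^{(N)},v)|\le Cs^{1-N}\|v\|_V$ for all $v\in V$. Now apply \eqref{eq:coercive}, and the boundedness of $u\mapsto\n\phi_u$ on $L^2$.
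\end{proof}

\subsection{The compression caused by a harmonic potential}

We write $\p_\nu^jh$ for $\n^jh(\nu,\dots,\nu)$ on $\Sigma$.

\begin{lemma}\label{lm:div}
Let $h$ be harmonic near $\overline M$ and let $u=R\n h$. Then, in $L^2(M)$,
\[
\dv u\sim\sum_{k\geq4}s^{-k}\dv u_k+\sum_{k\ge2}s^{-k}\Theta_k^\sharp
\]
with profiles $\Theta_k$. In each layer $\dv u_4=S:\n^2h$, and $\dv u_5$ is a differential expression in $h$ of order at most three. For $\pm\tau>0$,
\begin{equation}\label{eq:Theta}
\Theta_2=\theta^\pm e^{-|\tau|/\cp^\pm}\p_\nu^2h,\qquad
\Theta_3=\gamma^\pm\theta^\pm e^{-|\tau|/\cp^\pm}\p_\nu^3h+\sum_{|\alpha|\le2}C_\alpha(y,\tau)\,\p^\alpha h(y),
\end{equation}
where $\theta^\pm=\mp2[\mu]/(Z_{\rm p}\cp^\pm)$. The smooth functions $\gamma^\pm$ and the profiles $C_\alpha$ are independent of $h$, and $\gamma^+>\gamma^-$ on $\Gamma$.
\end{lemma}

\begin{proof}
We have $u_1=0$, $u_2=\n h$ and $u_3=-J\n h$. These fields are smooth across $\Gamma$, harmonic and divergence free. It follows that $U_1=U_2=0$, $\Psi_2=\Psi_3=0$ and $\phi_2=\phi_{\n h}$. By \eqref{eq:rec},
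\begin{equation}\label{eq:u4}
u_4=J^2\n h+\rho^{-1}(\n^2h)\n(2\mu+p)-(\n^2\Phi)\n h-\n\phi_2 .
\end{equation}
Take the divergence. The terms of first order in $h$ are $-\n\Delta\Phi\cdot\n h$ and $-\Delta\phi_2=4\pi G\n\rho\cdot\n h$, and they cancel. Since $\dv J^2\n h=4(\Omega\otimes\Omega):\n^2h$, what is left is $\n X:\n^2h=S:\n^2h$.

Next, $u_5=-Ju_4-Lu_3-\n\phi_3$. The field $Lu_3$ contains only first derivatives of $u_3$, because $\Delta u_3=0$ and $\dv u_3=0$. Moreover $\dv J\n\phi_2=0$ and $\Delta\phi_3=-4\pi G\dv(\rho u_3)$. So $\dv u_5$ is local in $h$, and of order at most three.

We turn to the profiles. For $k=3$, the right hand side of \eqref{eq:trac} is $-2[\mu](\n^2h)\nu$. Hence
\[
U_3^\nu=\frac{2[\mu]}{Z_{\rm p}}\,\p_\nu^2h\;e^{-|\tau|/\cp^\pm},\qquad
U_3^T=\frac{2[\mu]}{Z_{\rm s}}\big((\n^2h)\nu\big)^T e^{-|\tau|/\cs^\pm},
\]
where $e^{-|\tau|/\cs}$ means $0$ on a fluid side. This gives $\Theta_2=\p_\tau U_3^\nu$.

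Let $\equiv$ denote equality modulo differential expressions in $h$ of order at most two. Since $h$ is harmonic,
\[
\dv_\Sigma U_3^T\equiv d\,e^{-|\tau|/\cs^\pm},\qquad d=-2[\mu]Z_{\rm s}^{-1}\p_\nu^3h .
\]
The only nonlocal term in \eqref{eq:u4} has the local jump $[\n\phi_2]=-4\pi G[\rho](\p_\nu h)\nu$, so $[u_4]\equiv0$ on $\Gamma$. Also $\mathcal Bu_3\equiv0$. The problem for $U_4^\nu$ is therefore
\[
(\rho-\beta\p_\tau^2)U_4^\nu\equiv(\lambda+\mu)\p_\tau\dv_\Sigma U_3^T,\qquad
[\beta\p_\tau U_4^\nu+\lambda\dv_\Sigma U_3^T]\equiv0,\qquad[U_4^\nu]\equiv0,
\]
the last condition being imposed only on $\Gamma$. Its solution is
\[
U_4^\nu\equiv\pm\cs^\pm d\,e^{-|\tau|/\cs^\pm}+b^\pm e^{-|\tau|/\cp^\pm},
\]
where $\sum_\pm\rho^\pm\cp^\pm b^\pm=-2[\mu]d$ and, on $\Gamma$, $b^+-b^-=-(\cs^++\cs^-)d$. Thus $b^\pm=2[\mu]Z_{\rm p}^{-1}\gamma^\pm\p_\nu^3h$, with
\[
\gamma^+-\gamma^-=(\cs^++\cs^-)Z_{\rm p}/Z_{\rm s}>0\quad\text{on }\Gamma.
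\]
In $\Theta_3\equiv\p_\tau U_4^\nu+\dv_\Sigma U_3^T$ the shear exponentials cancel, and \eqref{eq:Theta} follows.
\end{proof}

\section{Products of harmonic functions}\label{sec:harm}

For an open ball $B$, let $\mathcal H(B)$ be the space of solutions of $\Delta h=4\pi Gm$ which tend to zero at infinity, where $m\in C_c^\infty(B)$ and $\int m=0$. In this section $K$ is a compact set, and $B$ lies in the unbounded component of $\R^3\setminus K$. We consider finite sums
\begin{equation}\label{eq:form}
\mathcal A(h,h')=\sum_{\alpha,\alpha'}\int\p^\alpha h\,\p^{\alpha'}h'\,d\kappa_{\alpha\alpha'},
\end{equation}
where the $\kappa_{\alpha\alpha'}$ are finite signed measures supported in $K$. Following Calder\'on \cite{Cal}, for $\xi\in\R^3\setminus0$ and a unit vector $\omega\perp\xi$ we set
\[
\zeta=\tfrac12(-i\xi+|\xi|\omega),\qquad\zeta'=\tfrac12(-i\xi-|\xi|\omega).
\]
The functions $e^{\zeta\cdot x}$ and $e^{\zeta'\cdot x}$ are harmonic, their product is $e^{-ix\cdot\xi}$, and $\zeta\cdot\zeta'=-|\xi|^2/2$.

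\begin{lemma}\label{lm:runge}
If $\mathcal A$ vanishes on $\mathcal H(B)\times\mathcal H(B)$, then $\sum\zeta^\alpha\zeta'^{\alpha'}\widehat\kappa_{\alpha\alpha'}(\xi)=0$ for all such $\xi,\omega$.
\end{lemma}

\begin{proof}
For fixed $h'\in\mathcal H(B)$, $\mathcal A(\cdot,h')$ is a distribution supported in $K$ which annihilates $\mathcal H(B)$. Its Newtonian potential is therefore constant on $B$. By analyticity and decay, this potential vanishes in the unbounded component of $\R^3\setminus K$. So $\mathcal A(\cdot,h')$ is the Laplacian of a compactly supported distribution, and it annihilates every function harmonic in $\R^3$. Repeat the argument in the second variable, and insert the two exponentials.
\end{proof}

The next lemma separates surface terms from volume terms.

\begin{lemma}\label{lm:surface}
Let $\Sigma\subset K$, and suppose that
\[
\mathcal A(h,h')=\sum_{j+j'=k}\int_\Sigma c_{jj'}\,\p_\nu^jh\,\p_\nu^{j'}h'+\mathcal A_1(h,h')+\mathcal A_2(h,h')
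\]
with smooth $c_{jj'}$. Here $\mathcal A_1$ is a form \eqref{eq:form} with smooth densities on $\Sigma$ and $|\alpha|+|\alpha'|<k$, and $\mathcal A_2$ is one with bounded densities on $\R^3$ and $|\alpha|+|\alpha'|\le k$. If $\mathcal A$ vanishes on $\mathcal H(B)\times\mathcal H(B)$, then $\sum c_{jj'}=0$.
\end{lemma}

\begin{proof}
For $b\in\R^3$, the mean of $(|\xi|\,\omega\cdot b)^j$ over $\omega$ is zero for odd $j$. For even $j$ it is a constant times $(|\xi|^2|b|^2-(\xi\cdot b)^2)^{j/2}$. By polarization, the mean $P_{\alpha\alpha'}(\xi)$ of $\zeta^\alpha\zeta'^{\alpha'}$ is a homogeneous polynomial of degree $|\alpha|+|\alpha'|$. Lemma~\ref{lm:runge} now gives the differential equation
\[
\sum P_{\alpha\alpha'}(-i\p)\,\kappa_{\alpha\alpha'}=0.
\]
Test it against $\epsilon^k\psi_1(y)\psi_2(x_3/\epsilon)$, where $\psi_1\in C^\infty(\Sigma)$, $\psi_2\in C_c^\infty(\R)$ and $\psi_2^{(k)}(0)=1$. The contributions of $\mathcal A_1$ and $\mathcal A_2$ are $O(\epsilon)$. In the limit $\epsilon\to0$ only the surface terms of order $k$ remain, with their polynomials evaluated at $\xi=\nu(y)$. For this $\xi$ we have $\zeta\cdot\nu=\zeta'\cdot\nu=-i/2$ for every $\omega$. Hence $\int_\Sigma\psi_1\sum c_{jj'}=0$.
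\end{proof}

The following proposition is the main tool for the recovery of $\lambda$.

\begin{proposition}\label{prop:cordes}
Let $\kappa$ be a real function and $S$ a field of real trace free symmetric matrices, both bounded, measurable and supported in $K$. If
\[
\int\kappa\,(S:\n^2h)(S:\n^2h')\,dx=0\qquad\text{for all }h,h'\in\mathcal H(B),
\]
then $\kappa S=0$ almost everywhere.
\end{proposition}

\begin{proof}
For a unit vector $n$, let $A(x,n)$ be the mean of $|S(x)(\omega-in)\cdot(\omega-in)|^2$ over unit vectors $\omega\perp n$. Since $\zeta'=-\overline\zeta$ and $S$ is real, Lemma~\ref{lm:runge} gives
\begin{equation}\label{eq:avg}
\int\kappa(x)A(x,\xi/|\xi|)\,e^{-ix\cdot\xi}dx=0,\qquad\xi\ne0.
\end{equation}
Let $Y_{lj}$, $|j|\le l$, be real spherical harmonics, orthonormal for the uniform probability measure on the sphere. Then $\sum_jY_{lj}^2=2l+1$. We show in Appendix~\ref{app} that
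\begin{equation}\label{eq:Aexp}
A(x,n)=\tfrac45|S(x)|^2+\sum_{l=2,4}\sum_jA_{lj}(x)Y_{lj}(n),\qquad
\Big((2l+1)\sum_jA_{lj}^2\Big)^{1/2}=r_l|S|^2,
\end{equation}
where $|S|^2=\tr S^2$, $r_2=4/7$ and $r_4=9/70$. Put $g=\kappa|S|^2$. By \eqref{eq:avg} and the Cauchy-Schwarz inequality,
\[
\tfrac45|\widehat g(\xi)|\le\sum_{l=2,4}\Big((2l+1)\sum_j\big|\widehat{\kappa A_{lj}}(\xi)\big|^2\Big)^{1/2}.
\]
Plancherel's theorem yields $\frac45\|g\|_{L^2}\le(r_2+r_4)\|g\|_{L^2}=\frac7{10}\|g\|_{L^2}$. So $g=0$.
\end{proof}

\section{The inverse problem}\label{sec:ip}

We now compare two planets, and mark the objects belonging to the second one with a tilde. Let $E$ be the unbounded component of the complement of the closure of $M\cup\td M$. A \emph{common patch} is a nonempty set $\Gamma_0=B_0\cap\p M$, where $B_0$ is an open ball with $B_0\cap M=B_0\cap\td M$ and $B_0\setminus\overline M\subset E$. If $M=\td M$ and $\p M$ is connected, every ball which meets $\p M$ defines one.

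The Neumann to Dirichlet map is $\mathcal Nf=u|_{\p M\times\R}$, where $u$ solves \eqref{eq:sys} with $F=0$.

\begin{theorem}\label{thm:seismic}
Let $\Gamma_0$ be a common patch of two planets, and let $T>0$. Assume that $\mathcal Nf=\td{\mathcal N}f$ on $\Gamma_0\times(0,T)$ for all $f\in C_c^\infty(\Gamma_0\times(0,T);\R^3)$. Then
\begin{equation}\label{eq:concl}
M=\td M,\qquad\Gamma=\td\Gamma,\qquad\rho=\td\rho,\qquad\mu=\td\mu,\qquad(\lambda-\td\lambda)S=0.
\end{equation}
In particular, if $S$ does not vanish on any nonempty open subset of $M$, the two planets are equal.
\end{theorem}

For the second theorem, let $B\subset E$ be an open ball. Given $m\in C_c^\infty(B\times(0,T))$ with $\int m\,dx=0$ at each time, let $h(\cdot,t)\in\mathcal H(B)$ be its potential. The \emph{tidal response} is $\mathcal Gm=\n\phi_u$, where $u$ solves \eqref{eq:sys} with $F=-\n h$ and $f=0$.

\begin{theorem}\label{thm:tidal}
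Let $T>0$. If $\mathcal Gm=\td{\mathcal G}m$ on $B\times(0,T)$ for all such $m$, then \eqref{eq:concl} holds.
\end{theorem}

\begin{remark}
The tensor $S$ depends only on $\rho$ and $\mu$, so the data tell us where it vanishes. If $S=0$ on a connected open subset of a layer, then $X$ is a conformal Killing field there, and in particular a polynomial of degree at most two. In a fluid layer in hydrostatic equilibrium, $X=-2\n(\Phi-(\Omega\cdot x)^2)$. There $S=0$ forces the Hessian of $\Phi-(\Omega\cdot x)^2$ to be a multiple of the identity, hence constant, and then $\rho$ is constant. So both the density and the bulk modulus of such a layer are determined, provided that its density is nowhere locally constant.
\end{remark}

We first pass to the Laplace transform. Use a source $\psi(t)\ell$ with $0\le\psi\in C_c^\infty((0,T/2))$, $\psi\not\equiv0$. The Laplace transform of $\psi$ is at least $ce^{-sT/2}$. By \eqref{eq:growth}, the times $t>T$ contribute at most $Ce^{-sT}\|\ell\|_{V^*}$ to the Laplace transform of the solution. So the hypothesis of Theorem~\ref{thm:seismic} implies
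\begin{equation}\label{eq:ND}
\|Rf-\td Rf\|_{L^2(\Gamma_0)}\le Ce^{-sT/2}\|f\|_{L^2},\qquad f\in C_c^\infty(\Gamma_0).
\end{equation}
If $h'\in\mathcal H(B)$ is the potential of $m'$, Green's formula gives
\begin{equation}\label{eq:pair}
\int m'\phi_u\,dx=(u,\n h').
\end{equation}
So the hypothesis of Theorem~\ref{thm:tidal} implies that $\mathcal T(h,h')=(R\n h,\n h')$ satisfies
\begin{equation}\label{eq:T}
\mathcal T(h,h')-\td{\mathcal T}(h,h')=O(s^{-\infty}),\qquad h,h'\in\mathcal H(B).
\end{equation}
We will show that \eqref{eq:T} implies \eqref{eq:concl}, and then that \eqref{eq:ND} implies \eqref{eq:T}. We write $\delta\rho=\rho-\td\rho$, and similarly for other quantities.

\subsection{Recovery from the tidal response}

\begin{proposition}\label{prop:tidal}
If \eqref{eq:T} holds, then so does \eqref{eq:concl}.
\end{proposition}

\begin{proof}
\emph{Step 1: the density.} By Lemma~\ref{lm:moments}, $\int\delta\rho\,\n h\cdot\n h'=0$ for $h,h'\in\mathcal H(B)$. Lemma~\ref{lm:runge} gives $|\xi|^2\widehat{\delta\rho}(\xi)=0$. Hence $\rho=\td\rho$, and so $M=\td M$, $\Phi=\td\Phi$ and $p=\td p$.

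\emph{Step 2: the shear modulus.} The term of order $s^{-4}$ in Lemma~\ref{lm:moments} now gives
\[
0=(a-\td a)(\n h,\n h')=2\int\delta\mu\,\n^2h:\n^2h'.
\]
Thus $|\xi|^4\widehat{\delta\mu}(\xi)=0$, and $\mu=\td\mu$. By Assumption~\ref{as:jump}, $\Gamma=\td\Gamma$. It follows that $V=\td V$ and $S=\td S$.

\emph{Step 3: $\lambda$ at the interfaces.} Let $u=R\n h$ and $u'=\td R'\n h'$. Then $Q_s(u,u')=(\n h,u')=\td{\mathcal T}(h,h')$ by \eqref{eq:recip}, while $\td Q_s(u,u')=(u,\n h')=\mathcal T(h,h')$. Subtracting, we obtain
\begin{equation}\label{eq:I}
\int_M\delta\lambda\,\dv u\dv u'\,dx=O(s^{-\infty}).
\end{equation}
We insert the expansions of Lemma~\ref{lm:div}, which applies to $u'$ with $-\Omega$ in place of $\Omega$.

Suppose that $0\le n\le3$ and that $\delta\lambda=\kappa^\pm(y)|x_3|^n+O(|x_3|^{n+1})$ on both sides of all of $\Sigma$. This is trivially true for $n=0$. Products of two profiles then contribute to \eqref{eq:I} from order $s^{-5-n}$ on. Products of a profile and an interior term contribute from order $s^{-7-n}$ on, and products of two interior terms from order $s^{-8}$ on. Set
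\[
w^\pm=n!\,\theta^\pm\td\theta^\pm\Big(\frac1{\cp^\pm}+\frac1{\td c_{\rm p}^{\,\pm}}\Big)^{-n-1}\kappa^\pm,
\]
which is a positive multiple of $\kappa^\pm$. By \eqref{eq:Theta}, the coefficient of $s^{-5-n}$ in \eqref{eq:I} is
\[
\int_\Sigma(w^++w^-)\,\p_\nu^2h\,\p_\nu^2h',
\]
plus, if $n=3$, a volume term of total order four in $h,h'$. The coefficient of $s^{-6-n}$ is
\[
\sum_\pm\int_\Sigma w^\pm\big(\gamma^\pm\p_\nu^3h\,\p_\nu^2h'+\td\gamma^\pm\p_\nu^2h\,\p_\nu^3h'\big),
\]
plus surface terms of total order at most four and volume terms of total order at most five. Here we use that $6+n\le9$, so that only the interior terms with $k=4,5$ occur. Both coefficients vanish for all $h,h'\in\mathcal H(B)$. Lemma~\ref{lm:surface}, with $k=4$ and $k=5$, gives
\[
w^++w^-=0,\qquad(\gamma^++\td\gamma^+)w^++(\gamma^-+\td\gamma^-)w^-=0 .
\]
On $\Gamma$ we have $\gamma^+>\gamma^-$ and $\td\gamma^+>\td\gamma^-$, so $w^\pm=0$. On $\p M$ the first equation reads $w^-=0$. We may therefore increase $n$ by one. After four such steps, $\delta\lambda=O(|x_3|^4)$.

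\emph{Step 4: $\lambda$ in the layers.} The profiles now contribute only $O(s^{-9})$ to \eqref{eq:I}. The coefficient of $s^{-8}$ gives
\[
\int_M\delta\lambda\,(S:\n^2h)(S:\n^2h')\,dx=0,\qquad h,h'\in\mathcal H(B).
\]
By Proposition~\ref{prop:cordes}, $\delta\lambda\,S=0$.
\end{proof}

This proves Theorem~\ref{thm:tidal}.

\subsection{Determination at the boundary}

Without gravity, the Taylor series of $\rho,\lambda,\mu$ at the boundary are determined by the data \cite{Rachele,dHNZ}. We need to include $p$ and $\n^2\Phi$, which depend on the whole unknown planet. Poisson's equation for $\Phi$ supplies the extra relation that makes this possible.

\begin{lemma}\label{lm:jets}
If \eqref{eq:ND} holds, then $\rho,\lambda,\mu,p$ and $\n^2\Phi$ agree with their counterparts to infinite order at $\Gamma_0$, from inside $M$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:ND} to the tractions of Section~\ref{ssec:osc}. The leading terms show that the solutions of \eqref{eq:half} for the two planets have the same boundary values, for all $y\in\Gamma_0$, $\eta\neq0$ and $f_0$. Use the orthonormal frame $e_1=\eta/|\eta|$, $e_2$, $e_3=\nu$. For $f_0=e_2$ we have $U_1(y,0)=(\rho\mu+\mu^2|\eta|^2)^{-1/2}e_2$. For $f_0=e_3$ we have $U_1(y,0)\to(\rho\beta)^{-1/2}e_3$ as $\eta\to0$. Hence $\rho,\lambda,\mu$ agree on $\Gamma_0$. Also $p=\td p=0$ there.

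Let $u$ and $u'$ be partial sums of \eqref{eq:exposc} for $Rf$ and $\td R'f'$, where $f=e^{is\varphi}f_0$, $f'=e^{-is\varphi}f_0'$ and $f_0,f_0'\in C_c^\infty(\Gamma_0)$. If the support of $\chi$ is small, they are smooth and supported near $\Gamma_0$, so they belong to both $V$ and $\td V$. By Proposition~\ref{prop:just} and \eqref{eq:recip}, $Q_s(u,u')$ and $\td Q_s(u,u')$ approximate $\int\td Rf\cdot f'$ and $\int Rf\cdot f'$, respectively. Thus for any $N$ we have
\begin{equation}\label{eq:QQ}
(Q_s-\td Q_s)(u,u')=O(s^{-N}),
\end{equation}
provided that the partial sums are long enough.

Put $W=\rho\n^2\Phi$. Assume inductively that for some $n\geq1$,
\[
(\delta\rho,\delta\lambda,\delta\mu,\delta p)=(\dot\rho,\dot\lambda,\dot\mu,\dot p)|x_3|^n+O(|x_3|^{n+1}),\qquad
\delta W=n(n-1)\dot W|x_3|^{n-2}+O(|x_3|^{n-1}),
\]
where the dotted quantities are functions on $\Gamma_0$. This holds for $n=1$, where we set $\dot W=0$. We must show that all the dotted quantities vanish. Since $\tr W=\rho(4\pi G\rho-2|\Omega|^2)$, we have $\tr\dot W=0$.

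The fields $u,u'$ are $O(s^{-1})$ and concentrated in $|x_3|\lesssim s^{-1}$. So the Coriolis terms contribute $O(s^{-n-2})$ to \eqref{eq:QQ}. The terms with $\Pi$ contribute $O(\|\delta\rho\,u\|\|u'\|+\|u\|\|\delta\rho\,u'\|)=O(s^{-n-3})$. The coefficient of $s^{-n-1}$ is the integral over $\Gamma_0$ of a bilinear form in $f_0(y)$ and $f_0'(y)$, and this form must vanish at each $y$. Choose $f_0(y)$ and $f_0'(y)$ so that the corresponding solutions of \eqref{eq:half} are plane waves $be^{k\cdot x}$ and $b'e^{k'\cdot x}$, with
\[
k=i\eta+q\nu,\qquad k'=-i\eta+q'\nu,\qquad q,q'>0 .
\]
Integrating in $\tau$ and dividing by $n!(q+q')^{-n-1}$, we get
\begin{multline}\label{eq:sym}
\dot\rho\,b\cdot b'+(\dot\lambda-\dot p)(k\cdot b)(k'\cdot b')+\dot\mu(k\cdot k')(b\cdot b')\\
+(\dot\mu+\dot p)(k\cdot b')(k'\cdot b)+(q+q')^2\,\dot Wb\cdot b'=0 .
\end{multline}

First take two shear waves, with $b=b'=e_2$ and $q^2=q'^2=|\eta|^2+\cs^{-2}$. Then
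\[
\dot\rho+\dot\mu(2q^2-\cs^{-2})+4q^2\dot W_{22}=0 .
\]
Since $\eta$ is arbitrary, $\dot\mu=\cs^2\dot\rho$, and the tangential block of $\dot W$ is $-\frac12\dot\mu I$.

Next take two pressure waves, with $b=k$, $b'=k'$ and $q^2=q'^2=|\eta|^2+\alpha$, where $\alpha=\cp^{-2}$. Then
\[
\dot\rho(2q^2-\alpha)+(\dot\lambda-\dot p)\alpha^2+(2\dot\mu+\dot p)(2q^2-\alpha)^2+4q^2\big(\dot W_{11}(q^2-\alpha)+\dot W_{33}q^2\big)=0 .
\]
This is a polynomial identity in $q^2$. Its values at $q^2=0$ and $q^2=\alpha$, and its leading coefficient, give
\[
\dot\lambda+2\dot\mu=\cp^2\dot\rho,\qquad\dot W_{33}=-\tfrac12\cp^2\dot\rho,\qquad2\dot\mu+\dot p+\dot W_{11}+\dot W_{33}=0 .
\]
Therefore $0=\tr\dot W=-(\cs^2+\frac12\cp^2)\dot\rho$. It follows that $\dot\rho,\dot\lambda,\dot\mu,\dot p,\dot W_{33}$ and the tangential block of $\dot W$ all vanish.

Finally, one pressure wave and one shear wave in \eqref{eq:sym} give $\dot W_{23}=0$. As $e_2$ is an arbitrary unit tangent vector, $\dot W=0$. This completes the induction.
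\end{proof}

\subsection{From the displacement to the gravitational field}

The next lemma says that the patch acts as a gravimeter. It requires no knowledge of the coefficients beyond their Taylor series at $\Gamma_0$.

\begin{lemma}\label{lm:grav}
Assume the conclusion of Lemma~\ref{lm:jets}. Let $f\in C_c^\infty(\Gamma_0)$ and $h\in\mathcal H(B)$, and set $u=Rf+R\n h$, $\td u=\td Rf+\td R\n h$. Suppose that $\int_{\Gamma_0}(u-\td u)\cdot f'=O(s^{-\infty})$ for every $f'\in C_c^\infty(\Gamma_0)$. Then
\[
\int_M\rho\,u\cdot\n h'-\int_{\td M}\td\rho\,\td u\cdot\n h'=O(s^{-\infty}),\qquad h'\in\mathcal H(B).
\]
The same holds with $R',\td R'$ in place of $R,\td R$.
\end{lemma}

\begin{proof}
We compare the expansions \eqref{eq:exp} for the two planets, and prove the following by induction on $k$:
\begin{enumerate}
\item[(a)] the profiles $U_k$ and $\Psi_{k+1}$ agree with their counterparts over $\Gamma_0$;
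\item[(b)] $\phi_{k-2}=\td\phi_{k-2}$ in $E$;
\item[(c)] $\phi_{k-2}$ and $u_k$ agree with their counterparts to infinite order at $\Gamma_0$, from inside.
\end{enumerate}
These statements are trivial for $k\le0$. Assume them for all indices smaller than $k$.

On $\p M$ the only condition on $U_k$ at $\tau=0$ is \eqref{eq:trac}, which does not contain $u_k$. So (a) follows from the locality of steps (ii) and (iii) in Section~\ref{ssec:smooth}.

By hypothesis, the sums $u_k+U_k|_{\tau=0}$ agree on $\Gamma_0$. Hence $u_k=\td u_k$ on $\Gamma_0$. By \eqref{eq:rec}, the inner trace of $\n\delta\phi_{k-2}$ on $\Gamma_0$ is zero. By \eqref{eq:phijump} and the induction hypothesis, neither $\delta\phi_{k-2}$ nor its normal derivative jumps across $\Gamma_0$. So the outer trace of $\n\delta\phi_{k-2}$ is zero as well. Now $\delta\phi_{k-2}$ is harmonic in $E$. By unique continuation it is constant there, and the constant is zero by decay at infinity. This is (b).

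It follows that the inner Cauchy data of $\delta\phi_{k-2}$ on $\Gamma_0$ vanish. The equation $\Delta\phi_{k-2}=-4\pi G\dv(\rho u_{k-2})$ then shows that $\delta\phi_{k-2}$ vanishes there to infinite order. By \eqref{eq:rec}, so does $\delta u_k$. This is (c).

The profiles $\Psi_k$ vanish outside the planets. The lemma now follows from (b), Proposition~\ref{prop:just} and \eqref{eq:pair}. The sign of $\Omega$ played no role.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seismic}]
Fix a ball $B\subset E$. We have \eqref{eq:ND}, and hence the conclusion of Lemma~\ref{lm:jets}. By \eqref{eq:ND} and \eqref{eq:recip}, the hypothesis of Lemma~\ref{lm:grav} holds for $R'f$ and $\td R'f$, for any $f\in C_c^\infty(\Gamma_0)$. So for $h\in\mathcal H(B)$, the quantity
\[
(R'f,\n h)=\int_{\Gamma_0}f\cdot R\n h
\]
is the same for the two planets, up to $O(s^{-\infty})$. This is the hypothesis of Lemma~\ref{lm:grav} for $R\n h$ and $\td R\n h$. A second application of that lemma gives \eqref{eq:T}, and Proposition~\ref{prop:tidal} gives \eqref{eq:concl}. The last assertion holds because $\lambda-\td\lambda$ is continuous in each layer.
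\end{proof}

\begin{remark}
For small $T$, one cannot conclude that $\lambda=\td\lambda$ for every planet. Let $\Omega=0$, let $M$ be a ball centered at $0$, and let $\rho$ be radial, so that \eqref{eq:hydro} holds. Suppose that $\rho$ and $\mu>0$ are constant near $0$. There $\n\Phi=bx$ with $b=4\pi G\rho/3$, and $S=0$. For the sources in either theorem, $\vartheta=\dv u$ and $w=\curl u$ satisfy, near $0$,
\[
\p_t^2\vartheta=\rho^{-1}\Delta(\beta\vartheta)+b\,x\cdot\curl w+4b\,\vartheta,\qquad
\p_t^2w=\cs^2\Delta w+b\,\n\vartheta\times x .
\]
This is a local system of wave equations, coupled in lower order terms. By finite speed of propagation, $\vartheta=0$ in a smaller ball for $0<t<T$, if $T$ is small. A change of $\lambda$ in that ball has no effect on $u$ for such times. We leave open whether surface data over a long time always determine $\lambda$ in the interior of $\{S=0\}$.
\end{remark}

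\appendix

\section{Proof of \eqref{eq:Aexp}}\label{app}

Fix $x$. By homogeneity we may assume that $|S|=1$. Since $\tr S=0$, the Cayley-Hamilton theorem gives $\tr S^4=\frac12$. Set
\[
a=Sn\cdot n,\qquad b=|Sn|^2-\tfrac13 .
\]
We have
\[
|S(\omega-in)\cdot(\omega-in)|^2=(S\omega\cdot\omega-a)^2+4(Sn\cdot\omega)^2 .
\]
The compression of $S$ to $n^\perp$ is $-\frac a2I+S_0$, where $S_0$ is trace free and $|S_0|^2=1+\frac12a^2-2|Sn|^2$. The means over $\omega$ of $S_0\omega\cdot\omega$, $(S_0\omega\cdot\omega)^2$ and $(Sn\cdot\omega)^2$ are $0$, $\frac14|S_0|^2$ and $\frac12(|Sn|^2-a^2)$. Therefore
\begin{equation}\label{eq:A}
A=\tfrac94a^2+\tfrac14|S_0|^2+2(|Sn|^2-a^2)=\tfrac14+\tfrac32|Sn|^2+\tfrac38a^2 .
\end{equation}

The function $b$ is a spherical harmonic of degree two. For $z\in\R^3$, write $(Sz\cdot z)^2=H_4+|z|^2H_2+|z|^4H_0$, with $H_l$ harmonic and homogeneous of degree $l$. Applying the Laplacian gives $8|Sz|^2=14H_2+20|z|^2H_0$. So on the unit sphere
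\[
a^2=\tfrac2{15}+\tfrac47b+H_4,
\]
and \eqref{eq:A} becomes
\[
A=\tfrac45+\tfrac{12}7\,b+\tfrac38H_4 .
\]

Denote the mean over the sphere by $\langle\cdot\rangle$. For any trace free symmetric matrix $P$, the moments of a standard Gaussian vector give
\[
\langle(Pn\cdot n)^2\rangle=\frac{2\tr P^2}{15},\qquad
\langle(Pn\cdot n)^4\rangle=\frac{48\tr P^4+12(\tr P^2)^2}{945}.
\]
The first formula with $P=S^2-\frac13I$ gives $\langle b^2\rangle=\frac1{45}$. The second with $P=S$ gives $\langle a^4\rangle=\frac4{105}$. By orthogonality,
\[
\langle H_4^2\rangle=\frac4{105}-\frac4{225}-\frac{16}{49}\cdot\frac1{45}=\Big(\frac4{35}\Big)^2 .
\]
Hence
\[
r_2=\sqrt5\cdot\frac{12}7\cdot\frac1{\sqrt{45}}=\frac47,\qquad r_4=3\cdot\frac38\cdot\frac4{35}=\frac9{70},
\]
which proves \eqref{eq:Aexp}.

\end{document}
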